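\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\hdet}{hdet}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Refl}{Ref}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ann}{ann}
\newcommand{\hs}{{\sf h}}
\newcommand{\mt}{{\sf m}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}
\title[Small Hopf actions]{Small Hopf actions and Auslander's theorem\\
for Artin-Schelter regular algebras}
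\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define smallness for semisimple Hopf actions on noetherian Artin-Schelter
regular Cohen-Macaulay algebras. An action is small exactly when Auslander's
theorem holds and the fixed subring is a maximal order, and one coefficient of
the Molien series decides this. We also characterize Auslander's theorem itself
by a condition on semi-invariants.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A finite subgroup $G$ of ${\rm GL}_n(\Bbbk)$ is called small if it contains no
pseudo-reflections. Auslander's theorem \cite{Au}, together with its converse,
says that $G$ is small exactly when the skew group algebra of
$A=\Bbbk[x_1,\dots,x_n]$ maps isomorphically onto $\End_{A^G}(A)$. The
noncommutative form of the problem concerns a semisimple Hopf algebra $H$ acting
on an Artin-Schelter (AS) regular algebra $A$, and the \emph{Auslander map}
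\[
\phi: A\# H\longrightarrow \End_{A^H}(A),\qquad \phi(a\# h)(x)=a\,(h\cdot x).
\]
Most work on $\phi$ assumes that the homological determinant $\hdet$ is trivial,
which corresponds to $G\subseteq{\rm SL}_n(\Bbbk)$. In that case $\phi$ was
conjectured to be bijective in \cite{BHZ1,CKWZ}.

Chen, Kirkman and Zhang \cite{CKZ2} verified this conjecture for group coactions
on down-up algebras. They also showed that the obvious notion of a small Hopf
action is wrong: $\phi$ can fail to be bijective even though no nontrivial Hopf
subalgebra has a regular fixed ring \cite[Remark 1.6]{CKZ2}. This led them to
the following problem \cite[Question 1.7]{CKZ2}:

\medskip
\noindent{\it Find a counterpart of smallness, for semisimple Hopf actions with
arbitrary homological determinant, under which $\phi$ is bijective.}
\medskip

The purpose of this paper is to solve that problem, with conditions that are
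necessary as well as sufficient.

The closest earlier work is that of Li and Zhu \cite{LZ}. For Cohen-Macaulay $A$
they prove that $\phi$ is bijective when $H$ is the group algebra of a group
without quasi-reflections in the sense of \cite{KKZ1}. Extending \cite{Zhu},
they also prove it for Hopf actions with trivial $\hdet$ on PI algebras. In
dimension two, Crawford treated small groups \cite{Cr1} and all group coactions
\cite{Cr2}. Further cases appear in \cite{BHZ2,GKMW}.

Throughout, $\Bbbk$ is algebraically closed of characteristic zero, and $A$ is a
noetherian connected graded AS regular algebra with $\GKdim A=n\geq 2$. We
assume that $A$ is \emph{Cohen-Macaulay} (CM), meaning that
\[
\min\{i\mid \Ext^i_A(M,A)\neq0\}+\GKdim M=n
\]
for all nonzero finitely generated left or right modules $M$. The Hopf algebra
$H$ is semisimple and acts on $A$ homogeneously and inner faithfully. This is
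the setting of \cite{BHZ1}, where it is conjectured that the CM condition is
automatic. We do not assume that $A$ is PI, Koszul, or generated in degree one.

For $h\in H$ put $\Tr_A(h,t)=\sum_i{\rm tr}(h|_{A_i})t^i$. We call the action
\emph{small} if $\Tr_A(h,t)$ has a pole of order at most $n-2$ at $t=1$ whenever
$h$ has trace zero on the regular representation of $H$. For $H=\Bbbk G$ this
says that $G$ contains no quasi-reflection. For $H=\Bbbk^G$ it says that the
Hilbert series of any two components of $A=\bigoplus_g A_g$ differ by a series
with a pole of order at most $n-2$. Writing $\hs_M$ for the Hilbert series of
$M$, we also define
\begin{equation}\tag{E0.0.1}\label{ref}
\Refl(A,H)=2\lim_{t\to1}
\frac{(\dim H)\,\hs_{A^H}(t)-\hs_A(t)}{(1-t)\,\hs_A(t)}.
\end{equation}
For a linear group acting on a polynomial ring this is the number of
pseudo-reflections; see \cite{Sta}, and \cite[Theorem 2.5]{KKZ1} for a
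noncommutative version. Our main result is the following.

\begin{theorem}\label{main}
The number $\Refl(A,H)$ is finite and nonnegative, and the following are
equivalent.
\begin{enumerate}
\item The $H$-action on $A$ is small.
\item $\Refl(A,H)=0$.
\item $A\# H$ is a prime maximal order.
\item The map $\phi$ is an isomorphism and $A^H$ is a maximal order.
\end{enumerate}
\end{theorem}

Maximal orders play the role of normal domains. Thus small actions are exactly
those for which $A\# H$ resolves a normal singularity $A^H$ in Auslander's
manner. By (2), this depends only on $\dim H$ and the Hilbert series of $A$ and
$A^H$. For groups, the implication from (1) to the bijectivity of $\phi$ is
\cite[Corollary 3.9]{LZ}. For $H=\Bbbk$, the conclusion (3) goes back to Stafford
\cite{St}, under the Auslander condition. Martin \cite{Ma} gave a maximal order
criterion for skew group rings of X-outer actions.

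Our second result isolates the bijectivity of $\phi$. For a character $\eta$ of
$H$, let $A_\eta=\{a\in A\mid h\cdot a=\eta(h)a\text{ for all }h\in H\}$.

\begin{theorem}\label{semi}
Let $\eta$ be either $\hdet$ or $\hdet^{-1}$. Then $\phi$ is an isomorphism if
and only if $\GKdim A/AA_\eta\leq n-2$.
\end{theorem}

For a polynomial ring the condition says that the semi-invariants of weight
$\eta$ have no common factor. The two theorems have the following consequences.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every action with trivial homological determinant is small.
\item If $A^H$ is AS Gorenstein, then $\phi$ is an isomorphism if and only if the
action is small, if and only if $\hdet$ is trivial.
\item Suppose that $n=2$, or that $A/\mathfrak p$ is a domain for each graded
prime $\mathfrak p$ with $\GKdim A/\mathfrak p=n-1$. Then $\phi$ is an
isomorphism if and only if the action is small.
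\end{enumerate}
\end{corollary}

Part (1) for groups is \cite[Conjecture 1.3]{LZ}. Together with Theorem
\ref{main} it contains the conjecture of \cite{BHZ1} recalled above. Part (2)
supplies the link anticipated in \cite[Remark 1.6(2)]{CKZ2}: a Gorenstein fixed
ring with nontrivial $\hdet$ forces Auslander's theorem to fail. We do not know
whether the condition on $A^H$ in Theorem \ref{main}(4) can always be omitted, as
it can in parts (2) and (3).

The proof of Theorem \ref{main} studies a bilinear form on the Grothendieck ring
of $H$, the leading term of the Euler form on modules of codimension one. The
division of these modules into faithful and unfaithful ones is modelled on the
theory of hereditary noetherian prime rings \cite{LR}. The positivity of the form
is proved in the manner of Zariski's lemma on the fibres of a surface.

Section 1 sets up the form, Section 2 proves the results above, and Section 3
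gives examples.

\section{Preliminaries}

Put $B=A\# H$ and let $e\in H$ be the integral with $\epsilon(e)=1$. We identify
$A$ with $Be$ and $R:=A^H$ with $eBe$. The algebra $B$ is noetherian of global
dimension $n$ and is CM \cite[Proposition 3.3]{BHZ1}, and $A$ is finitely
generated over $R$ on both sides \cite[\S4.4]{Mo}.

A \emph{module} means a finitely generated graded left $B$-module unless we say
otherwise. A \emph{bimodule} is graded and finitely generated on each side. We
have $B^{op}\cong A^{op}\# H^{cop}$, and passing to $(A^{op},H^{cop})$ preserves
our hypotheses and smallness. So every statement has a right-handed version.

If $W$ is a finite-dimensional graded $H$-module and $M$ is a module, then
$M\otimes W$ is a module, with $A$ acting on $M$ and $H$ acting diagonally. The
projective modules are the $A\otimes W$, and
$\Hom_B(A\otimes W,M)=\Hom_H(W,M)$.

For a finitely generated graded $A$-module $M$, the quotient $\hs_M/\hs_A$ lies
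in $\mathbb Z[t^{\pm1}]$, and $\GKdim M$ is the order of the pole of $\hs_M$ at
$1$ \cite[Corollary 2.2]{SZ}. The value of $\hs_M/\hs_A$ at $1$ is the
\emph{rank} of $M$, and $M$ is \emph{torsion} if its rank is zero. By the CM
condition, nonzero graded left ideals of $A$ have positive rank. Since $A$ has
rank one, it follows that $A$ is a domain.

For a locally finite graded vector space $V$ that is bounded below, set
\[
\mt(V)=\limsup_{t\to1^-}\frac{\hs_V(t)}{(1-t)\hs_A(t)},
\]
and call $V$ \emph{negligible} if $\mt(V)=0$. On torsion modules $\mt$ is
additive and takes nonnegative integer values. A module is negligible if and only
if its GK-dimension is at most $n-2$. By \cite[Theorem 0.3]{BHZ1},
\begin{equation}\tag{E1.0.1}\label{bhz}
\phi\text{ is an isomorphism}\iff B/BeB\text{ is negligible.}
\end{equation}
We will use two facts repeatedly. First, a negligible module $Y$ has
$\Hom_B(Y,B)=\Ext^1_B(Y,B)=0$, by the CM condition. Second, if $Y$ is a
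negligible right module and $X$ is a module, then each $\Tor^B_p(Y,X)$ is
negligible, being a subquotient of a finite sum of shifts of $Y$.

By \cite[Theorems 0.2 and 4.1]{RRZ}, $B$ is skew Calabi-Yau. That is, $B$ is
perfect over its enveloping algebra $B^{\rm env}$, and
$\RHom_{B^{\rm env}}(B,B^{\rm env})\cong U[-n]$, where $U$ is a shift of
${}^1B^\nu$ for a graded automorphism $\nu$. On $H$, this automorphism is a
winding automorphism by $\hdet$, up to an inner automorphism. If $e_\eta\in H$
denotes the central primitive idempotent of a character $\eta$, we therefore have
\begin{equation}\tag{E1.0.2}\label{nak}
\{\nu(e),\nu^{-1}(e)\}=\{e_{\hdet},e_{\hdet^{-1}}\}.
\end{equation}
The first lemma is a form of the left-right symmetry of duality in \cite{VdB}.

\begin{lemma}\label{dual}
Let $M$ be a bimodule and $E=\Ext^q_B(M,B)$. Then $E$ is a bimodule,
$\GKdim E\leq\GKdim M$, and $E\,\nu^{-1}(I)=0$ for every ideal $I$ with $IM=0$.
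\end{lemma}

\begin{proof}
Since $M$ is perfect as a left module,
\[
\RHom_{B^{\rm env}}(M,B^{\rm env})
\cong\RHom_{B^{\rm env}}(B,\RHom_B(M,B)\otimes B)
\cong U\otimes_B\RHom_B(M,B)[-n].
\]
The same computation on the other side gives an isomorphism
$U\otimes_BE\cong E'\otimes_BU$ respecting both actions, where
$E'=\Ext^q_{B^{op}}(M,B)$. Now $E$ is finitely generated on the right, $E'$ is
finitely generated on the left, and $E'I=0$. This proves the first and third
assertions. For the second, take $I$ to be the left annihilator of $M$. Then
$B/I$ embeds in a finite sum of shifts of $M$.
\end{proof}

\begin{lemma}\label{ext}
Let $M$ be a bimodule and $X$ a module.
\begin{enumerate}
\item $\Ext^q_B(M,X)$ is negligible for $q\geq2$. If $M$ embeds in a projective
left module, this also holds for $q=1$.
\item If $\Ext^1_B(M,X)$ is negligible, then so is $\Ext^1_B(M,B)\otimes_BX$.
\end{enumerate}
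\end{lemma}

\begin{proof}
We first prove (1) for $X=B$. Put $E^q=\Ext^q_B(M,B)$ and let $q$ be the largest
index for which $E^q$ is not negligible, if there is one. Let $p$ be least with
$F:=\Ext^p_{B^{op}}(E^q,B)\neq0$. The CM condition gives $p\leq1$. If $p=0$ then
$F$ embeds in a projective module. If $p=1$, dualizing a projective presentation
of $E^q$ embeds $F$ in a module of projective dimension at most one. Such modules
have no nonzero negligible submodule, so $F$ is not negligible.

Consider the spectral sequence with $E_2^{i,-j}=\Ext^i_{B^{op}}(E^j,B)$, which
converges to $M$ placed in total degree zero. No differential enters position
$(p,-q)$, since $p\leq 1$. Those leaving it land in subquotients of
$\Ext^*_{B^{op}}(E^j,B)$ with $j>q$, and these are negligible by Lemma
\ref{dual}. Hence $E_\infty^{p,-q}\neq0$, so $q=p\leq1$. The term
$E_\infty^{1,-1}$ is a subquotient of the kernel of $M\to M^{**}$. Thus $q=0$ if
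$M$ embeds in a projective module.

For general $X$, use the spectral sequence
$\Tor^B_p(E^q,X)\Rightarrow\Ext_B^{q-p}(M,X)$. It gives (1) at once. It also
shows that the kernel of $E^1\otimes_BX\to\Ext^1_B(M,X)$ is filtered by
subquotients of $\Tor^B_r(E^r,X)$ with $r\geq2$, which gives (2).
\end{proof}

For PI algebras the next lemma is \cite[Theorem 1.4(1)]{LZ}, and our treatment of
the central idempotent follows that paper.

\begin{lemma}\label{prime}
The $B$-module $A$ is faithful and $B$ is prime.
\end{lemma}

\begin{proof}
The smash product of an $H$-semiprime noetherian algebra with a semisimple Hopf
algebra is semiprime \cite[Theorem 0.5]{SV}, so $B$ is semiprime. Let
$N=\ann_B(A)$ and let $N'$ be the annihilator of $N$. Then $N\cap N'=0$, and $N$
is the annihilator of $N'$.

Since $A_R$ is finitely generated, $B/N$ embeds in a finite sum of shifts of
$A=Be$. By Lemma \ref{ext}, $\Ext^1_B(B/N,N)$ is negligible. Let $\xi$ be the
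image of ${\rm id}_N$ in this right module. If $\xi b=0$, then right
multiplication by $b$ on $N$ agrees with right multiplication by some $x\in N$,
so $b-x\in N'$. Therefore $B/(N\oplus N')$ is a quotient of $\xi B$ and is
negligible. It follows that the projection $N\oplus N'\to N$ extends to $B$, and
so is right multiplication by some $f\in B_0=H$. Then $f\in N$ and $1-f\in N'$,
so $f$ is a central idempotent with $N=Bf$.

If $f$ kills an $H$-module $W$, then by centrality it kills $A\otimes W$. As
$fA=0$, it kills all tensor powers of $A$. By inner faithfulness, every simple
$H$-module occurs in such a power \cite[Corollary 10]{PQ}. Hence $f=0$ and $N=0$.

Finally let $I$ be a nonzero ideal. Then $Ie\neq0$ by faithfulness, so
$eIe\neq0$ by semiprimeness. Since $eBe$ is a domain, $B$ is prime.
\end{proof}

A proper factor of a prime noetherian algebra of finite GK-dimension $m$ has
GK-dimension at most $m-1$. In particular $B/I$ is torsion for each nonzero
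graded ideal $I$.

Let $K=K_0(H)\otimes\mathbb Q$ be the rational Grothendieck ring of $H$-modules.
It has a homomorphism $\dim:K\to\mathbb Q$ and an anti-involution $*$ given by
duality. Let $\tau(x)$ be the coefficient of the trivial module in $x$. The simple
modules form an orthonormal basis for the inner product $\tau(x^*y)$. The element
$\delta=[H]/\dim H$ satisfies
\[
\delta^*=\delta,\qquad x\delta=\delta x=(\dim x)\delta,\qquad
\tau(\delta)=1/\dim H.
\]

For a module $M$ let $\ch_M=\sum_i[M_i]t^i$. A finite resolution of $M$ by modules
$A\otimes W_j$ gives
\[
\ch_M=\ch_A\,q_M,\qquad q_M=\sum_j(-1)^j\ch_{W_j}\in K[t^{\pm1}].
\]
In particular $\ch_A=q_\Bbbk^{-1}$ is a rational function. Put $\kappa_M=q_M(1)$.
This class is additive in $M$, and $\dim\kappa_M$ is the rank of $M$. The
resolution also gives
\begin{equation}\tag{E1.3.1}\label{euler}
\chi(M,X):=\sum_i(-1)^i\hs_{\Ext^i_B(M,X)}=\tau\big(q_M(t^{-1})^*\ch_X(t)\big).
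\end{equation}

A \emph{test module} is a torsion module of projective dimension at most one.

\begin{lemma}\label{test}
Every $x\in K_0(H)$ with $\dim x=0$ equals $\kappa_N$ for some test module $N$.
\end{lemma}

\begin{proof}
Taking direct sums, it suffices to treat $x=\pm([W]-w)$, where $W$ is simple of
dimension $w$. Put $F=A\otimes W$. The quotient $F/BeF$ is torsion, so $eF$
contains $w$ homogeneous elements that are linearly independent over $A$. They
define an injection from a sum of $w$ shifts of $A$ into $F$. Its cokernel has
class $[W]-w$.

On the other hand $B$, and hence $F$, embeds in a finite sum of shifts of $A$ by
Lemma \ref{prime}. Linear algebra over the quotient division ring of $A$ shows
that the projection of $F$ to a suitable $w$ of these summands is still
injective. Its cokernel has class $w-[W]$.
\end{proof}

Let $D\in K$ be the class of the one-dimensional $H$-module
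$\Ext^n_A(\Bbbk,A)$. Its character is $\hdet^{\pm1}$, the sign depending on
conventions \cite{KKZ2}.

\begin{lemma}\label{rho}
There is $\rho\in K$ with $\dim\rho=0$ and
\[
\ch_A/\hs_A=\delta+(1-t)\rho+O((1-t)^2).
\]
\begin{enumerate}
\item The action is small if and only if $\rho=0$.
\item $\Refl(A,H)=2(\dim H)\,\tau(\rho)$.
\item $\rho=-\rho^*D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $F(t)=\ch_A/\hs_A$ are rational and bounded on $(0,1)$, so $F$
is regular at $1$. If $N$ is torsion then $\ch_N/\hs_A$ tends to zero, that is,
$F(1)\kappa_N=0$. Lemma \ref{test} gives $F(1)(1-\delta)=0$. Since $\dim F(t)=1$,
we obtain $F(1)=\delta$ and $\dim\rho=0$.

(1) The action is small exactly when the character of $\rho$ vanishes on the
kernel of the regular character. This kernel is a complement to $\Bbbk1$ in $H$,
and the character of $\rho$ vanishes at $1$. Now use the linear independence of
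the simple characters.

(2) This follows from $\hs_R=\tau(\ch_A)$.

(3) We have $\Ext^i_B(\Bbbk,A\otimes W)=(\Ext^i_A(\Bbbk,A)\otimes W)^H$. Hence
$\chi(\Bbbk,A\otimes W)=(-1)^nt^{-\ell}\tau(D[W])$ for every $H$-module $W$ in
degree zero, where $\ell$ is the AS index. By \eqref{euler},
$q_\Bbbk(t^{-1})^*\ch_A(t)=(-1)^nt^{-\ell}D$, that is,
\[
\ch_A(t)=(-1)^nt^{-\ell}\ch_A(t^{-1})^*D.
\]
Dividing this identity by its image under $\dim$ gives $F(t)=F(t^{-1})^*D$.
Compare the coefficients of $1-t$.
\end{proof}

Define a bilinear form and a subspace of $K$ by
\[
\langle x,y\rangle=\tau(x^*\rho y),\qquad Z=\{x\in K\mid \rho x=0\}.
\]
Lemma \ref{rho}(3) gives $\rho^*=-D^*\rho$. Thus $Z$ lies in both the left and
the right radical of the form. Note that $\delta\in Z$. For modules we write
$\langle N,M\rangle$ in place of $\langle\kappa_N,\kappa_M\rangle$.

If $M$ is torsion, expanding $\ch_M=\ch_Aq_M$ at $t=1$ gives
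\begin{equation}\tag{E1.5.1}\label{vec}
v(M):=\lim_{t\to1}\frac{\ch_M}{(1-t)\hs_A}=\mt(M)\,\delta+\rho\kappa_M.
\end{equation}
The vector $v(M)$ is additive, is unchanged by shifts, and vanishes for
negligible $M$. We call $M$ \emph{balanced} if $\kappa_M\in Z$, or equivalently if
$v(M)\in\mathbb Q\delta$.

\begin{lemma}\label{form}
Let $N$ and $M$ be torsion modules.
\begin{enumerate}
\item After division by $(1-t)\hs_A$, the series $\chi(N,M)$ tends to
$\langle N,M\rangle$ and $\chi(N,B)$ tends to $-\mt(N)$ as $t\to1$.
\item If $N$ is a bimodule or a test module, then
$\mt(\Ext^1_B(N,B))=\mt(N)$ and
\[
-\mt(\Ext^1_B(N,M))\leq\langle N,M\rangle\leq\mt(\Hom_B(N,M)).
\]
The second inequality is an equality if $\Ext^1_B(N,M)$ is negligible.
\item If $\langle X,M\rangle\geq0$ for all test modules $X$, or if
$\langle X,M\rangle\leq0$ for all of them, then $M$ is balanced.
\end{enumerate}
\end{lemma}

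\begin{proof}
(1) The first limit is $\tau(\kappa_N^*v(M))$ by \eqref{euler}, and
$\kappa_N^*\delta=0$. For the second, $\ch_B=\hs_A[H]$ gives
$\chi(N,B)=\hs_A(t)\dim q_N(t^{-1})$, while
$\dim q_N(t)=\mt(N)(1-t)+O((1-t)^2)$.

(2) The groups $\Ext^i_B(N,-)$ with $i\geq2$ are negligible by Lemma \ref{ext},
or are zero. Also $\Hom_B(N,B)=0$. Apply (1).

(3) Apply Lemma \ref{test} to both $x$ and $-x$. This gives
$\tau(x^*\rho\kappa_M)=0$ whenever $\dim x=0$. The same holds for $x=\delta$, so
$\rho\kappa_M=0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{semi}}

Let $Q$ be the Goldie quotient ring of $B$. Its corner $eQe$ is the quotient ring
of $R$. The \emph{right order} of a nonzero ideal $I$ is
\[
O_r(I)=\{q\in Q\mid Iq\subseteq I\},
\]
which we identify with the endomorphisms of the left module $I$. A prime
noetherian ring is a maximal order if and only if it equals the left and the
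right order of each of its nonzero ideals \cite[Proposition 5.1.4]{MR}.

\subsection{Orders of ideals}
The form $\langle\ ,\ \rangle$ measures the size of right orders.

\begin{proposition}\label{order}
Let $I$ be a nonzero graded ideal, and put $\bar B=B/I$ and $\Gamma=O_r(I)$.
\begin{enumerate}
\item $\mt(\Gamma/B)=\langle\bar B,\bar B\rangle$, and this number is zero only if
$\Gamma=B$.
\item If $I/I^2$ is negligible, then $\langle\bar B,\bar B\rangle=\mt(\bar B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{dual}, $\Gamma\subseteq\Hom_B(I,B)$ is a bimodule. By Lemma
\ref{ext}, $\Ext^i_B(I,I)$ is negligible for $i\geq1$. So, up to Hilbert series
of negligible spaces, $\hs_\Gamma-\hs_B$ equals
\[
\chi(I,I)-\chi(B,B)=-\hs_{\bar B}-\chi(\bar B,B)+\chi(\bar B,\bar B).
\]
By Lemma \ref{form}(1) the leading terms of the first two summands cancel, and
the formula follows. If $\Gamma/B$ is negligible, then $\Gamma=B\oplus X$ as left
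modules. Hence $IX\subseteq X\cap B=0$, and $X=0$.

(2) The space $\Ext^1_B(\bar B,\bar B)$ is a quotient of $\Hom_B(I/I^2,\bar B)$.
Every map $I/I^2\to\bar B$ lands in the largest negligible submodule of $\bar B$,
so this space is negligible. Since $\Hom_B(\bar B,\bar B)=\bar B$, the assertion
follows from Lemma \ref{form}(2).
\end{proof}

The following reduction to graded ideals is standard.

\begin{lemma}\label{graded}
If $O_r(I)=B$ for all nonzero graded ideals $I$, then the same holds for all
nonzero ideals.
\end{lemma}

\begin{proof}
Let $I$ be a nonzero ideal and $I'$ its graded ideal of highest degree terms.
Choose $y_1,\dots,y_s\in I$ whose highest terms generate $I'$ as a left ideal. For
$0\neq q\in O_r(I)$ put $m(q)=\max_i(\deg y_iq-\deg y_i)$. Right multiplication by
$q$ raises degrees in $I$ by at most $m(q)$, and induces a nonzero endomorphism
of $I'$ of degree $m(q)$. By hypothesis this is right multiplication by some
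$b\in B_{m(q)}$, so $m(q)\geq0$. Either $q=b$ or $m(q-b)<m(q)$. By induction,
$q\in B$.
\end{proof}

\subsection{Modules of codimension one}
Let $\cP$ be the set of graded primes $P$ of $B$ with $\GKdim B/P=n-1$. Call a
torsion module $C$ \emph{critical} if $\mt(C)>0$ and $\mt(C')=\mt(C)$ for every
nonzero graded submodule $C'$. In that case $v(C')=v(C)$ as well. A nonzero
homogeneous map between critical modules is injective.

A nonzero torsion module contains a nonzero graded submodule with least $\mt$,
and this submodule is negligible or critical. By noetherianity, every torsion
module has a finite filtration with negligible or critical factors.

\begin{lemma}\label{crit}
Let $C$ be a critical module.
\begin{enumerate}
\item If $C$ is killed by $P\in\cP$, then $v(B/P)$ is a positive multiple of
$v(C)$.
\item If all nonzero graded submodules of $C$ are faithful, then $C$ is balanced.
\end{enumerate}
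\end{lemma}

\begin{proof}
(1) Proper factor rings of $B/P$ by graded ideals are negligible, so $\ann C=P$.
Among finite intersections of annihilators of homogeneous elements of $C$, choose
$L$ with $\mt(L/P)$ least. For each homogeneous $c\in C$, the submodule $Lc$ is
then negligible, hence zero. Thus $L=P$, and $B/P$ embeds in a finite sum of
shifts of $C$. Consequently $B/P$ has a filtration whose factors are nonzero
submodules of shifts of $C$, and (1) follows.

(2) By Lemma \ref{form}(2,3), it suffices to show that $V=\Hom_B(N,C)$ is
negligible for every torsion module $N$. By filtering $N$, we may assume that $N$
is critical and $V\neq0$. Then a shift of $N$ embeds in $C$, so $N$ is faithful.

We now argue as in the density theorem. Choose homogeneous $x_1,x_2,\ldots\in N$
inductively so that $L_jx_j\neq0$, where $L_1=B$ and
$L_j=\bigcap_{i<j}\ann(x_i)$ for $j>1$. This is possible because $B/L_j$ is
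torsion, so that $L_j\neq0$, and $N$ is faithful. For each $s$ the graded map
\[
\bigoplus_{j=1}^sV(-\deg x_j)\longrightarrow C,\qquad
(f_j)\longmapsto\sum_jf_j(x_j),
\]
is injective. Indeed, take a homogeneous element of the kernel with last nonzero
entry $f_j$. Multiplying by $L_j$ gives $f_j(L_jx_j)=0$, whereas $f_j$ is
injective. Hence $s\,\mt(V)\leq\mt(C)$ for all $s$, and $\mt(V)=0$.
\end{proof}

\begin{lemma}\label{span}
For each torsion module $M$ there are rational numbers $c_P\geq0$, almost all
zero, such that
\[
\kappa_M-\sum_{P\in\cP}c_P\,\kappa_{B/P}\in Z.
\]
In particular, if $B/P$ is balanced for every $P\in\cP$, then $\rho=0$.
\end{lemma}

\begin{proof}
Negligible modules are balanced, so we may assume that $M$ is critical. Choose a
nonzero graded submodule $C$ whose annihilator $P$ is maximal among the
annihilators of such submodules. Then $P$ is prime and $v(C)=v(M)$. If $P=0$,
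apply Lemma \ref{crit}(2). Otherwise $P\in\cP$, and Lemma \ref{crit}(1) gives
$v(M)=c\,v(B/P)$ with $c>0$. By \eqref{vec}, $\kappa_M-c\,\kappa_{B/P}\in Z$.

If every $B/P$ is balanced, then so is every torsion module. Lemma \ref{test} then
gives $\rho=\rho(1-\delta)=0$.
\end{proof}

\begin{proposition}\label{idem}
If $\rho\neq0$, then $O_r(I)\neq B$ for some nonzero graded ideal $I$.
\end{proposition}

\begin{proof}
By Lemma \ref{span} there is $P\in\cP$ with $B/P$ not balanced. We claim that
$P^j/P^{j+1}$ is negligible for some $j\geq1$. Suppose not, so that
$\mt(B/P^j)\geq j$ for all $j$. Applying Lemma \ref{crit}(1) to the critical
factors of the modules $P^i/P^{i+1}$ gives $v(B/P^j)=a_jv(B/P)$, with
$a_j\to\infty$.

Let $N$ be a test module. Then $\Ext^1_B(N,B/P^j)$ is a quotient of
$\Ext^1_B(N,B)$. By \eqref{vec} and Lemma \ref{form}(2),
\[
a_j\langle N,B/P\rangle=\langle N,B/P^j\rangle\geq-\mt(N)\qquad\text{for all }j.
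\]
Hence $\langle N,B/P\rangle\geq0$. By Lemma \ref{form}(3), $B/P$ is balanced.
This contradiction proves the claim.

Put $I=P^j$ with $j$ as in the claim. Each $P^{j+i}/P^{j+i+1}$ is a quotient of
$(P^j/P^{j+1})\otimes_BP^i$, so $I/I^2$ is negligible. Proposition \ref{order}
gives $\mt(O_r(I)/B)=\mt(B/I)>0$.
\end{proof}

\subsection{Positivity}

\begin{proposition}\label{pos}
We have $\langle x,x\rangle\geq0$ for all $x\in K$. Consequently
$\tau(\rho)\geq0$, and $\tau(\rho)=0$ only if $\langle x,x\rangle=0$ for all $x$.
\end{proposition}

\begin{proof}
Since $\delta\in Z$, Lemma \ref{test} lets us assume that $x=\kappa_N$ for a
torsion module $N$. The trivial module is a summand of $H$, so
$N\otimes H\cong N\oplus N'$ for a torsion module $N'$. Moreover
$\kappa_N+\kappa_{N'}=\kappa_N[H]=0$.

Let $c_P$ and $c'_P$ be coefficients given by Lemma \ref{span} for $N$ and $N'$.
Put $w_P=c_P+c'_P$, so that $\sum_Pw_P\kappa_{B/P}\in Z$. On the finite set of $P$
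with $w_P>0$, define
\[
g_{PP'}=w_Pw_{P'}\langle B/P,B/P'\rangle,\qquad y_P=c_P/w_P.
\]
All row sums and all column sums of $(g_{PP'})$ vanish, because $Z$ lies in both
radicals. If $P\neq P'$, then $P\not\subseteq P'$ and so $\Hom_B(B/P,B/P')=0$.
Lemma \ref{form}(2) gives $g_{PP'}\leq0$ in this case. Therefore
\[
\langle x,x\rangle=\sum_{P,P'}g_{PP'}y_Py_{P'}
=-\frac12\sum_{P\neq P'}g_{PP'}(y_P-y_{P'})^2\geq0.
\]

In particular $\tau(\rho)=\langle1,1\rangle\geq0$. Suppose equality holds. Then $1$
is isotropic for the semidefinite symmetric form
$\langle x,y\rangle+\langle y,x\rangle=\tau(x^*(\rho+\rho^*)y)$, so it lies in the
radical of that form. This means $\rho+\rho^*=0$, and the symmetric form vanishes.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{rho}, (1) says that $\rho=0$ and (2) says that $\tau(\rho)=0$.
Proposition \ref{pos} gives $\Refl(A,H)\geq0$.

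(1) $\Leftrightarrow$ (2). One direction is clear. If $\tau(\rho)=0$, then
Propositions \ref{pos} and \ref{order}(1) give $O_r(I)=B$ for all nonzero graded
$I$. Hence $\rho=0$ by Proposition \ref{idem}.

(1) $\Leftrightarrow$ (3). The ring $B$ is prime by Lemma \ref{prime}. If
$\rho=0$, then all right orders of nonzero ideals equal $B$, by Proposition
\ref{order}(1) and Lemma \ref{graded}. By symmetry the same is true of left
orders. The converse is Proposition \ref{idem}.

(1) $\Rightarrow$ (4). Put $\bar B=B/BeB$. Since $\rho=0$, we have
$v(\bar B)=\mt(\bar B)\delta$. But $\tau(v(\bar B))=0$, because $e\bar B=0$. So
$\bar B$ is negligible, and $\phi$ is an isomorphism by \eqref{bhz}. (For groups
this step is the argument of \cite[Theorem 3.7]{LZ}.)

Next let $\mathfrak a$ be a nonzero ideal of $R$, and let $q\in eQe$ satisfy
$\mathfrak aq\subseteq\mathfrak a$. Then
$B\mathfrak aBq=B\mathfrak aq\subseteq B\mathfrak aB$. By (3),
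$q\in B\cap eQe=R$. The other side is symmetric, so $R$ is a maximal order.

(4) $\Rightarrow$ (1). Suppose that $\phi$ is an isomorphism and $\rho\neq0$. By
Propositions \ref{idem} and \ref{order}(1), there is a nonzero graded ideal $I$
such that, with $\Gamma=O_r(I)$, the bimodule $X=\Gamma/B$ is not negligible.

If $eXe=0$, then $XeB$ is a left $B/BeB$-module and $X/XeB$ is a right
$B/BeB$-module. Both would be negligible by \eqref{bhz}, which is impossible.
Hence
\begin{equation}\tag{E2.6.1}\label{over}
e\Gamma e\supsetneq R.
\end{equation}
The nonzero ideal $eIe$ of $R$ is stable under right multiplication by
$e\Gamma e$. So $R$ is not a maximal order.
\end{proof}

\subsection{Semi-invariants}

\begin{proof}[Proof of Theorem \ref{semi}]
Put $I=BeB$, $\bar B=B/I$ and $I_\eta=Be_\eta B$. By \eqref{nak}, $I_\eta$ is
$\nu(I)$ or $\nu^{-1}(I)$. Under the identification $Be=A$ we have
$I_\eta e=AA_\eta$, so
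\[
A/AA_\eta=(B/I_\eta)e.
\]
If $\phi$ is an isomorphism, then $B/I$ is negligible by \eqref{bhz}. Hence so are
$B/I_\eta$ and $A/AA_\eta$.

Conversely, suppose that $A/AA_\eta$ is negligible. As a left ideal, $I$ is
generated by finitely many homogeneous elements of $eB$. So $I/(I\cap I_\eta)$ is
a quotient of a finite sum of shifts of $Be/I_\eta e$, and is negligible. The
ideals $I\cap\nu(I)$ and $I\cap\nu^{-1}(I)$ have the same Hilbert series. Thus, for
either choice of $\eta$, the bimodule $Y=I/(I\cap\nu^{-1}(I))$ is negligible.

Let $E=\Ext^1_B(\bar B,B)$. By Lemma \ref{dual}, $E\nu^{-1}(I)=0$. So $EI$ is a
quotient of $E\otimes_BY$ and is negligible. Since $I=I^2$, we have
$\Hom_B(I,\bar B)=0$ and hence $\Ext^1_B(\bar B,\bar B)=0$. By Lemma \ref{ext}(2),
$E/EI=E\otimes_B\bar B$ is negligible too. Now Lemma \ref{form}(2) gives
$\mt(\bar B)=\mt(E)=0$, and \eqref{bhz} completes the proof.
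\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Here $D=1$, so $\rho=-\rho^*$ by Lemma \ref{rho}(3). Hence $\tau(\rho)=0$, and
Theorem \ref{main} applies.

(2) By (1) and Theorem \ref{main}, it suffices to show that $\hdet$ is trivial
when $\phi$ is an isomorphism. Since $R$ is AS Gorenstein, $A_{\hdet^{-1}}=Rj$ for
a nonzero homogeneous element $j$, the Jacobian of Kirkman and Zhang
\cite[Theorem 2.4]{KZ}. By Theorem \ref{semi}, $0=\mt(A/Aj)=\deg j$. So $j$ is a
scalar and $\hdet$ is trivial.

(3) Assume that $\phi$ is an isomorphism. We must show that $\rho=0$.

Suppose first that $n=2$ and $\rho\neq0$. Take $\Gamma$ as in \eqref{over}. The
module $\Gamma e$ has rank one and embeds in its double dual. Since $B$ has global
dimension two, this double dual is projective of rank one, so it is $A\otimes W$
with $\dim W=1$. Right multiplication gives a graded linear injection
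\[
e\Gamma e\hookrightarrow\End_B(A\otimes W)\cong\End_B(A)\cong R.
\]
Comparing Hilbert series contradicts \eqref{over}.

Now assume the hypothesis on primes. Let $P\in\cP$ and put
$\mathfrak a=P\cap A$. Then $\bar A=A/\mathfrak a$ is an $H$-prime $H$-module
algebra of GK-dimension $n-1$. Applying \cite[Theorem 0.5]{SV} to $H$ and then to
$H^*$ shows that $(\bar A\# H)\# H^*$ is semiprime. This is a matrix ring over
$\bar A$ \cite[\S9.4]{Mo}, so $\bar A$ is semiprime. Let
$\mathfrak p_1,\dots,\mathfrak p_s$ be its minimal primes, and put
$J_i=\bigcap_{j\neq i}\mathfrak p_j\neq0$.

We claim that $\bar A$ is a critical $B$-module. Let $L$ be a nonzero graded
$H$-stable left ideal of $\bar A$. Its left annihilator is an $H$-stable ideal,
and so is zero by $H$-primeness. Thus $L$ contains the direct sum of the $J_iL$,
and each $J_iL$ embeds as a nonzero left ideal in $\bar A/\mathfrak p_i$. This ring
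is a domain or is negligible, so $\mt(J_iL)=\mt(\bar A/\mathfrak p_i)$. Therefore
$\mt(L)\geq\sum_i\mt(\bar A/\mathfrak p_i)\geq\mt(\bar A)$, proving the claim.

Let $C$ be any critical module killed by $\mathfrak a$. By \eqref{bhz},
$eC\neq0$. This gives a nonzero homogeneous map $\bar A\to C$, whence
$v(C)=v(\bar A)$. So $v(M)\in\mathbb Qv(\bar A)$ for every module $M$ killed by
$\mathfrak a$. Taking $M=\bar A\otimes H$ shows that $v(\bar A)\in\mathbb Q\delta$.
Taking $M=B/P$ then shows that $B/P$ is balanced. By Lemma \ref{span}, $\rho=0$.
\end{proof}

\section{Examples}

We return to the down-up algebras
\[
\mathbb D_\beta=\Bbbk\langle d,u\rangle/(d^2u-\beta ud^2,\ du^2-\beta u^2d),
\qquad\beta\neq0,
\]
for which $n=3$ and the monomials $d^i(ud)^ju^k$ form a basis.

\begin{example}\label{exdu}
Let a finite group $G=\langle a,b\rangle$ grade $A=\mathbb D_\beta$ by
$\deg_Gd=a$ and $\deg_Gu=b$. The relations force $a^2$ and $b^2$ to be central.
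For $H=\Bbbk^G$, the following are equivalent:
\begin{enumerate}
\item the action is small;
\item $\phi$ is an isomorphism;
\item $\langle a\rangle\langle ba\rangle=G=\langle ba\rangle\langle b\rangle$.
\end{enumerate}
Condition (3) is equivalent to the sufficient condition of
\cite[Lemma 2.2]{CKZ2}, which is therefore also necessary.

Theorem \ref{main} gives (1) $\Rightarrow$ (2). The module $A/Au$ has
GK-dimension two, and its $G$-support is $\langle a\rangle\langle ba\rangle$. If
this set is not $G$, then shifting the $G$-grading gives a module that is killed by
$e$ and is not negligible, so (2) fails. The right module $A/dA$ deals with the
other equality. Thus (2) $\Rightarrow$ (3).

Assume (3). Here $K=\mathbb QG$ and
$\ch_A=(1-at)^{-1}(1-ba\,t^2)^{-1}(1-bt)^{-1}$. Let $\pi_g$ be the averaging
idempotent of $\langle g\rangle$, which is the value of $(1-t)(1-gt)^{-1}$ at
$t=1$. The product rule gives
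\[
\rho=y\,\pi_{ba}\pi_b+\pi_a\,y'\,\pi_b+\pi_a\pi_{ba}\,y''
\]
with $\dim y=\dim y'=\dim y''=0$. By (3), $\pi_a\pi_{ba}=\pi_{ba}\pi_b=\delta$, so
$\rho=\pi_ay'\pi_b$. We have $D=(a^2b^2)^{\pm1}$ by \cite[Lemma 1.5]{CKZ2}, and
hence $\rho D=\rho$. Lemma \ref{rho}(3) now gives $\rho^*=-\rho$. So
$\Refl(A,H)=0$, and (1) holds.

For instance, take $G=S_3\times\langle c\rangle$ with $c$ of order three, and let
$a=(s,c)$ and $b=(s',c)$ for distinct transpositions $s,s'$. This coaction is
small, and its homological determinant is nontrivial.
\end{example}

The next example is the kind of coaction that prompted the problem in the
introduction; compare \cite[Example 2.1]{CKZ1}.

\begin{example}
In Example \ref{exdu}, let $G$ be dihedral of order $8$, with $a$ a rotation of
order four and $b$ a reflection. The monomial $d^i(ud)^ju^k$ lies in $R$ exactly
when $i\equiv0\pmod 4$ with $j,k$ even, or $i\equiv1\pmod4$ with $j,k$ odd. Hence
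\[
\hs_R=\frac{1+t^4}{(1-t^2)(1-t^4)^2},\qquad
\frac{8\,\hs_R}{\hs_A}=1+(1-t)+O((1-t)^2).
\]
By \eqref{ref}, $\Refl(A,H)=2$, so the action is not small. The Molien series thus
detects reflections that are invisible in the fixed rings of Hopf subalgebras.
Theorem \ref{semi} locates the obstruction. The semi-invariants of weight $\hdet$
form the component $A_{a^2}=Rd^2$, and they have the common factor $d^2$.
\end{example}

\begin{example}
Suppose that $\hs_A=(1-t)^{-n}$ and $\hs_R=\prod_{i=1}^n(1-t^{d_i})^{-1}$. Then
Lemma \ref{rho} and \eqref{ref} give
\[
\dim H=\prod_id_i,\qquad\Refl(A,H)=\sum_i(d_i-1).
\]
These are the formulas of Shephard and Todd for the order of a reflection group
and for its number of reflections. Theorem \ref{main} shows that $\Refl(A,H)$
continues to behave like such a count for every semisimple Hopf action, in that it
is nonnegative and vanishes exactly for small actions.
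\end{example}

We end with the point left open in the introduction.

\begin{question}
Is $A^H$ always a maximal order?
\end{question}

By Theorem \ref{main}, a positive answer would make smallness equivalent to the
bijectivity of $\phi$ in all cases. Theorem \ref{semi} decides the bijectivity of
$\phi$ whatever the answer may be.

\end{document}
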